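\documentclass[12pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[T1]{fontenc}
\usepackage{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remarks}[theorem]{Remarks}
\newtheorem{example}[theorem]{Example}

\def\htop{h_{\rm top}}
\def\calS{\mathcal S}
\def\calR{\mathcal R}

\begin{document}
\title{The onset of chaos and Feigenbaum's law\\
for maps with negative Schwarzian derivative.}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Feigenbaum predicted that the period doublings in a family $af$ of
unimodal maps accumulate at a universal rate $\delta=4.669\ldots$
Renormalization theory confirms this under a transversality hypothesis on
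the family. A related conjecture asserts that the entropy of $af$ is
monotone in $a$ when $f$ is symmetric with negative Schwarzian derivative.

We consider all unimodal maps $f$ of $[0,1]$ with negative Schwarzian
derivative and a non-degenerate maximum at a point $c\geq 1/2$, so in
particular the symmetric ones. We prove that each period doubling of the
main cascade takes place exactly once, and that the entropy never returns
to zero after having become positive. When $f$ is real-analytic we prove
that the transversality hypothesis always holds, and with it Feigenbaum's
law. For every $c<1/2$ there is a family whose entropy does return to zero.
\end{abstract}

\section{Introduction}

In 1978, Feigenbaum \cite{F} and Coullet and Tresser \cite{CT} studied
families such as $f_a=af$, with $f$ a map of the unit interval having a
single quadratic maximum. As $a$ grows, the critical point becomes periodic
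of period $1,2,4,\ldots$ at parameters $a_0<a_1<a_2<\cdots$, and chaos sets
in at their limit $a_\infty$. They found numerically that
\begin{equation}
 \lim_{n\to\infty}\frac{a_n-a_{n-1}}{a_{n+1}-a_n}=\delta=4.669\ldots
 \label{law}
\end{equation}
regardless of the choice of $f$.

Their explanation was that a renormalization operator has a hyperbolic
fixed point, with $\delta$ as its only expanding eigenvalue. This is now a
theorem, through the work of Lanford \cite{La}, Eckmann and Wittwer
\cite{EW}, Sullivan \cite{Su}, Lyubich \cite{Ly} and others; see also
\cite{CEL,FMP}. It yields (\ref{law}) for a family which crosses the stable
manifold of the fixed point \emph{transversally}. Generic families do so,
and Lyubich showed by complex methods that the quadratic family does. For a
given $f$, however, hyperbolicity does not tell us whether the crossing is
transversal, nor how many crossings there are.

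The last question is part of the monotonicity problem. The topological
entropy $\htop$ is monotone in the quadratic family \cite{MT,T}, but for
other families it need not be \cite{Z,B}. The examples of Nusse and Yorke
\cite{NY} and of Kolyada \cite{K} even have negative Schwarzian derivative.
A long-standing conjecture (see the survey \cite{St}) says that $\htop(af)$
is monotone if $f$ has negative Schwarzian derivative and is also
symmetric. Levin, Shen and van Strien \cite{LSS} obtained monotonicity for
maps with suitable holomorphic extensions, and Smania \cite{Sm} recently
gave a real proof for $|x|^\ell+c$, $\ell>1$. Both results rely on much
more than the sign of the Schwarzian derivative.

We answer here both questions about the crossing, for a class which
includes the symmetric maps. Suppose that $f$ has negative Schwarzian
derivative and a non-degenerate maximum at $c\geq1/2$. Then the cascade is
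traversed once, without reversals, and $\htop(af)=0$ iff $a\leq a_\infty$
(Theorem \ref{thm onset}). This is the zero-entropy case of the conjecture.
If $f$ is real-analytic then the crossing is transversal and (\ref{law})
holds (Theorem \ref{thm law}). The bound $1/2$ is sharp for the first
result (Example \ref{ex sharp}). We do not prove monotonicity of the
entropy above $a_\infty$, so the full conjecture remains open.

The parameter dependence of the $2^n$-th iterate $T_n$ is described by a
vector field $Q_n$. Its value at the critical value is a weighted kneading
sum, of the kind which Tsujii \cite{T} expressed as a determinant. One
level is carried to the next by a transfer operator,
\[ Q_{n+1}=Q_n+\frac{Q_n\circ T_n}{T_n'}\, . \]
When $T_n$ is convex, this operator preserves the cone of positive
decreasing functions and at least doubles their minimal slope. Smania
\cite{Sm} likewise differentiates such sums in the space variable and
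obtains signs from convexity, and an invariant cone at the fixed point was
used by Eckmann and Epstein \cite{EE}. In our situation $T_n$ need not be
convex. We then restore the cone by a M\"obius change of coordinate, and
an inequality between three lengths guarantees that this can be done
indefinitely. At the first level the inequality follows from $c\geq1/2$.

\section{Renormalization in M\"obius charts}

\begin{definition}
We write $\calS$ for the set of $C^3$ maps $f:[0,1]\to[0,1]$ with
$f(0)=f(1)=0$ such that $f'$ vanishes at a single point $c$, where $f(c)=1$
and $f''(c)<0$, and such that
$Sf=f'''/f'-\frac32(f''/f')^2<0$ away from $c$.
\end{definition}

Fix $f\in\calS$ and let $f_a=af$, $0<a\leq1$. The substitution $z=1-x/a$
puts the critical value at the origin and turns $f_a$ into
\begin{equation}
 T(z)=1-f\big(a(1-z)\big),\qquad 1-1/a\leq z\leq 1 .
\end{equation}
This map sends both end points to $1$ and attains its minimum $0$ at
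$\zeta_0=1-c/a$. We set
\[ T_n=T^{2^n},\qquad R_n=T_n(0). \]

We define parameter sets $D_0\supset D_1\supset\cdots$, open in $(0,1]$,
and for $a\in D_n$ points $0<\zeta_n<b_n$ with the following properties:
$T_n(b_n)=b_n$, $T_n(\zeta_n)=0$, and $\zeta_n$ is the only critical point
of $T_n$ in $[0,b_n]$, while the iterates $T^j$, $j<2^n$, have none. Start
with $D_0=(c,1]$ and $b_0=1$. For $a\in D_n$ let $b_{n+1}$ be the fixed
point of $T_n$ on the decreasing lap $[0,\zeta_n]$, let
$\lambda_n=|T_n'(b_{n+1})|$ and put
\[ E_n=\{a\in D_n: R_n\leq\zeta_n\},\qquad
   D_{n+1}=\{a\in D_n:\zeta_n<R_n<b_n\}. \]
When $a\in D_{n+1}$, the map $T_n$ is a diffeomorphism from $[0,b_{n+1}]$
onto $[b_{n+1},R_n]$, and we let $\zeta_{n+1}$ be the preimage of
$\zeta_n$. The required properties then hold at level $n+1$. All these
points are $C^1$ functions of $a$.

The equation $R_n=\zeta_n$ in $D_n$ says that the critical point lies on a
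cycle of period $2^{n+1}$, of period doubling type. The set
$D_\infty=\bigcap_nD_n$ consists of the parameters which are infinitely
renormalizable of this type. We note for later use:

\begin{lemma}\label{lem boundary}
Let $n\geq0$ and let $a\notin D_n$ be a limit of parameters in $D_n$ with
$R_n\leq b_n$. If $n=0$ then $a=c$. If $n\geq1$ then $a\in D_{n-1}$ and
$R_{n-1}=\zeta_{n-1}$. Conversely, near a parameter of this kind every
point of $D_n$ lies in $E_n$ and has $\lambda_n<1$.
\end{lemma}
Proof: We begin with the last claim. If $R_{n-1}-\zeta_{n-1}$ is small and
positive, then $T_{n-1}$ maps $[0,\zeta_n]$ onto the short interval
$[\zeta_{n-1},R_{n-1}]$, on which $T_{n-1}'$ is small. So $|T_n'|<1$ on
$[0,\zeta_n]$, whence $R_n<\zeta_n$ and $\lambda_n<1$. For $n=0$ the
interval $[0,\zeta_0]$ is itself short and the conclusion is the same.

Now let $a$ be a limit as stated. If $a=c$, the above forces $n=0$.
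Otherwise let $k<n$ be maximal with $a\in D_k$. By continuity $R_k=b_k$ or
$R_k=\zeta_k$. In the first case $R_{k+1}=b_k>b_{k+1}$, an open condition
which the approximating parameters violate. In the second case these
parameters eventually lie in $E_{k+1}$, so $n=k+1$. \qed\\

For $\gamma\geq-1$ we call the coordinate $z/(1+\gamma z)$ \emph{the chart
$\gamma$}. The point $z=1$ has coordinate $P_\gamma=1/(1+\gamma)$, with
$P_{-1}=+\infty$. One passes from the chart $\gamma$ to the chart
$\gamma+\Gamma$ by the map $z\mapsto z/(1+\Gamma z)$. We use the same
letters for maps and points in all charts, and write
\[ m_n=|T_n'|^{-1/2}. \]
Since $ST_n=-2m_n''/m_n$ is negative, $m_n$ is strictly convex on each lap,
in every chart. Bounding $m_n$ by a chord, we get for $z,z'$ in one lap
\begin{equation}
 |T_nz-T_nz'|\geq\frac{|z-z'|}{m_n(z)\,m_n(z')}\, . \label{chord}
\end{equation}
The M\"obius map $M$ \emph{osculating} $T_n$ at $z$ is the one with the
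same 2-jet there. It does not depend on the chart. As $|M'|^{-1/2}$ is the
tangent line to $m_n$ at $z$, we have
\begin{equation}
 |M'|\geq|T_n'|\quad\mbox{on the lap of $z$, up to the pole of $M$.}
 \label{tangent}
\end{equation}

\begin{lemma}\label{lem convex}
Let $a\in D_n$, $a<1$.
\begin{enumerate}
\item[(a)] If $R_n\geq\zeta_n$ then $\lambda_n>1$.
\item[(b)] In the chart $-1$ the map $T_n$ is convex on $[0,b_n)$.
\item[(c)] Suppose $a\in D_{n+1}$ and $R_{n+1}\leq b_{n+1}$, and let $N$
osculate $T_n$ at $R_n$. For each $r\in[b_n,P_\gamma]$ there is
$r'\in(R_n,r]$ such that $N$ maps $[R_n,r']$ onto $[R_{n+1},r]$.
\end{enumerate}
\end{lemma}
Proof: (a) Take $z_0\in[0,b_{n+1})$ with $T_nz_0=\zeta_n$. The map $T_n^2$
increases on $[z_0,\zeta_n]$ from $0\leq z_0$ to $R_n\geq\zeta_n$ and fixes
$b_{n+1}$. Its derivative is therefore at least $1$ somewhere on either side
of $b_{n+1}$. Strict convexity of $m_{n+1}$ gives $\lambda_n^2>1$.

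(b) In this chart $T$ is defined on $(a-1,\infty)$ and tends to infinity at
both ends, so $\int m_0^{-2}$ diverges at both ends. On the first lap the
convex function $m_0$ must then tend to $0$ at $a-1$, and so it increases.
On the second lap it cannot have a positive derivative anywhere. Thus $T$
is convex.

Suppose that $T_k$ is convex, $k<n$. On $[0,\zeta_{k+1}]$ the map $T_{k+1}$
is an increasing convex function of a convex function. Furthermore,
\[ T_{k+1}''(b_{k+1})=(\lambda_k^2-\lambda_k)\,T_k''(b_{k+1})\geq0 . \]
So $m_{k+1}'\leq0$ at $b_{k+1}$, whence on all of $(\zeta_{k+1},b_{k+1}]$.
This shows that $T_{k+1}$ is convex.

(c) The claim is independent of the chart, so we use the chart $-1$. By (b),
$N$ is convex and increases to $+\infty$ as $z$ goes from $R_n$ to its pole
(which may be $+\infty$). This settles the case $r=+\infty$. For finite
$r$, note that the convex function $N(z)-z$ is negative at $R_n$. By
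(\ref{tangent}) it vanishes at some point of $(R_n,b_n]$. It is positive
from there up to the pole, so $N$ reaches the value $r$ no later than at
$z=r$. \qed

\section{A transfer operator for the parameter derivative}

A dot will denote the derivative with respect to $\log a$, the chart being
held fixed. In the chart $0$ we have $\dot T=-Q_0T'$ with $Q_0(z)=1-z$.
The chain rule gives
\begin{equation}
 \dot T_n=-Q_nT_n',\qquad
 Q_n(z)=\sum_{j=0}^{2^n-1}\frac{Q_0(T^jz)}{(T^j)'(z)}\, . \label{Qn}
\end{equation}
For $a\in D_n$ the sum has no singularity on $[0,b_n]$. We regard $Q_n$ as
a vector field, so that (\ref{Qn}) holds in every chart. Explicitly, when
$\tilde z=z/(1+\Gamma z)$,
\begin{equation}
 \tilde Q(\tilde z)=\frac{Q(z)}{(1+\Gamma z)^2},\qquad
 \tilde Q'(\tilde z)=Q'(z)-\frac{2\Gamma\,Q(z)}{1+\Gamma z}\, .
 \label{change}
\end{equation}
We have $\dot\zeta_0=Q_0(\zeta_0)$. Differentiating $R_n=T_n(0)$ and
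$T^{2^n-1}(\zeta_n)=\zeta_0$ we find
\begin{equation}
 \dot R_n=|T_n'(0)|\,Q_n(0),\qquad \dot\zeta_n=Q_n(\zeta_n).
 \label{speeds}
\end{equation}
Suppose that $R_n\leq b_n$. For $z\in[0,b_{n+1}]$ the point $y=T_nz$ lies
in $[b_{n+1},R_n]$, and splitting the sum in two halves yields
\begin{align}
 Q_{n+1}(z)&=Q_n(z)-m_n(z)^2\,Q_n(y), \label{rec}\\
 Q_{n+1}'(z)&=Q_n'(z)+Q_n'(y)-2m_n(z)m_n'(z)\,Q_n(y). \label{rec der}
\end{align}
In particular,
\begin{equation}
 Q_{n+1}(b_{n+1})=(1-1/\lambda_n)\,Q_n(b_{n+1}). \label{end}
\end{equation}

The first step may be computed directly. In the chart $0$, with $x=a(1-z)$,
\[ Q_1(z)=\frac1a\left(x+\frac{f(x)}{f'(x)}\right),\qquad
   Q_1'(z)=-\frac{f^3}{f'^2}\left(\frac1f\right)''(x). \]
On $(c,1)$ the function $1/f$ has negative Schwarzian derivative and
increases to infinity. So $|(1/f)'|^{-1/2}$ is positive, convex and tends
to $0$ at $1$, whence $(1/f)''>0$. For $c<a<1$ there is thus a number
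$w=w(a)>0$, continuous in $a$, with
\begin{equation}
 Q_1'\leq-2w\quad\mbox{on $[0,b_1]$, in the chart $0$.} \label{first}
\end{equation}

\subsection{Positivity in a moving chart}

From now on, and until the closing remarks, we assume that $c\geq1/2$.

\begin{proposition}\label{prop cone}
Let $n\geq1$, $a\in D_n$ and $R_n\leq b_n$. There is a chart
$\gamma_n\geq0$ in which:
\begin{enumerate}
\item[(i)] $Q_n(b_n)>0$, and $Q_n'\leq-2^nw$ on $[0,b_n]$.
\item[(ii)] The M\"obius map $M_n$ osculating $T_n$ at $0$ sends an
interval $[-\ell,0]$ onto an interval $[R_n,r]$, where
\[ \ell+2b_n\leq r\leq P_{\gamma_n}. \]
\end{enumerate}
\end{proposition}
Proof: For $n=1$ take $\gamma_1=0$ and $r=1$. Property (i) follows from
(\ref{end}), (\ref{first}) and Lemma \ref{lem convex}(a). Since
$T(1-1/a)=1$, the bound (\ref{tangent}) shows that $M_0$, followed to the
left from $0$, reaches the value $1$ within a distance $1/a-1$. By Lemma
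\ref{lem convex}(c) so does $M_1=N\circ M_0$. As $b_1<\zeta_0$,
\[ \ell+2b_1\leq\frac1a-1+2\left(1-\frac ca\right)
   =1+\frac{1-2c}{a}\leq1 . \]

Suppose now that (i) and (ii) hold at level $n$, and that $a\in D_{n+1}$
and $R_{n+1}\leq b_{n+1}$. We work in the chart $\gamma_n$, drop the index
$n$, and write $\beta=b_{n+1}$ and $s=|T_n'(0)|=m(0)^{-2}$. By Lemma
\ref{lem convex}(a) we have $m(\beta)<1$, and (\ref{end}) gives
$Q_{n+1}(\beta)>0$. There are two cases.

\medskip\noindent
\emph{Case 1: $m'(0)\geq0$.} Then $m'\geq0$ on $[0,\beta]$, so $s>1$, and
(\ref{rec der}) gives $Q_{n+1}'\leq-2^{n+1}w$. We keep the chart and the
point $r$. By Lemma \ref{lem convex}(c), $M_{n+1}=N\circ M_n$ reaches $r$
within the distance $\ell$. Since $\beta<b$, property (ii) persists.

\medskip\noindent
\emph{Case 2: $m'(0)<0$.} Put $\omega=m(0)|m'(0)|$. Integrating
$M_n'(z)=-(m(0)+m'(0)z)^{-2}$, we see that $M_n$ takes the value $R+h$ at
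the point $-l(h)$, where
\begin{equation}
 \frac1{l(h)}=\frac sh-s\omega,\qquad 0<h<1/\omega. \label{lh}
\end{equation}
Let $H=r-R$ and $e=(2b-R)/H>0$. Property (ii) says that
$0<\ell=l(H)\leq(1-e)H$. Therefore $e<1$ and
\begin{equation}
 s(1-\omega H)\geq\frac1{1-e}>1. \label{steep}
\end{equation}
In particular $s>1$. We define
\[ \Gamma=\frac{s\omega}{s-1},\qquad \gamma_{n+1}=\gamma_n+\Gamma. \]

To verify (i), note that $m<1$ on $[0,\beta]$, since $m$ is convex and
smaller than $1$ at both ends. As $Q$ is positive and decreasing,
(\ref{rec}) gives $Q_{n+1}(z)\geq(1-m(z)^2)Q(y)$. In view of (\ref{change})
and (\ref{rec der}), it is enough to show that
\begin{equation}
 -m(z)m'(z)\leq\frac{1-m(z)^2}{1/\Gamma+z},\qquad 0\leq z\leq\beta.
 \label{absorb}
\end{equation}
This is clear where $m'(z)\geq0$. Where $m'(z)<0$, convexity gives
$|m'(z)|\leq|m'(0)|$ and $m(z)\leq m(0)-z|m'(z)|$. Hence
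\[ \frac{1/m(z)-m(z)}{|m'(z)|}\geq\frac{1/m(0)-m(0)}{|m'(0)|}+z
   =\frac1\Gamma+z, \]
which is (\ref{absorb}).

To verify (ii), set $g=\Gamma H$ and $v=ge=\Gamma(2b-R)$. Since
$s\omega=(s-1)\Gamma$, the bound (\ref{steep}) reads
$(s-1)(1-g)\geq e/(1-e)$. So $0<g<1$ and $v<e$, and
\[ s-1\geq\frac{v}{g(1-g)(1-e)}\geq\frac{4v}{1-v}\, . \]
It follows that
\begin{equation}
 \sqrt s\geq1+2v,\qquad s(1-v)\geq1+v. \label{sv}
\end{equation}
Our new point $r$ will be the old fixed point $b$. Put $h=b-R$ and note
that $\Gamma h\leq\Gamma b\leq v$. By Lemma \ref{lem convex}(c), $M_{n+1}$
reaches $b$ within the distance $l(h)$. From (\ref{lh}) and (\ref{sv}),
\[ \frac1{l(h)}-\Gamma=\frac{s(1-\Gamma h)}{h}\geq\frac{1+v}{h}\, . \]
Thus the new chart has no pole on $[-l(h),0]$, and in that chart the
interval has length at most $h/(1+v)$. Next, (\ref{chord}) gives
$R-\beta\geq\beta\sqrt s$, so $2\beta\leq R/(1+v)$ by (\ref{sv}). The change
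of chart only makes $\beta$ smaller. Marking the new coordinates by a
tilde, we arrive at
\[ \tilde\ell+2\tilde\beta\leq\frac{h+R}{1+v}=\frac b{1+v}
   \leq\frac b{1+\Gamma b}=\tilde b\leq P_{\gamma_{n+1}}, \]
as required. \qed

\begin{corollary}\label{cor signs}
Let $n\geq0$ and $a\in D_n$.
\begin{enumerate}
\item[(a)] If $R_n=\zeta_n$ then $\dot R_n>\dot\zeta_n$.
\item[(b)] If $a\in E_n$ and $\lambda_n=1$ then $\dot\lambda_n>0$.
\item[(c)] If $n\geq1$ and $a\in D_\infty$ then $\dot R_n/R_n\geq2^nw$ in
the chart $0$.
\end{enumerate}
\end{corollary}
Proof: For $n\geq1$ we use the chart $\gamma_n$. The bound (\ref{steep})
was deduced from property (ii) at level $n$ and $R_n\leq b_n$ alone. So in
all three situations,
\begin{equation}
 m_n'(0)\geq0\qquad\mbox{or}\qquad m_n(0)<1. \label{alt}
\end{equation}
When $R_n\geq\zeta_n$ we have $m_n(b_{n+1})<1$, and either alternative gives
$|T_n'(0)|>1$.

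For $n\geq1$, claim (a) now follows from (\ref{speeds}) and property (i).
For $n=0$ we have $\dot R_0-\dot\zeta_0=|T'(0)|\,Q_1(0)$, which is positive
by (\ref{end}) and (\ref{first}).

If $\lambda_n=1$, differentiation of $T_n(b_{n+1})=b_{n+1}$ gives
$\dot b_{n+1}=\frac12Q_n(b_{n+1})$, and then
\[ \dot\lambda_n=\big(-Q_n'+m_n'Q_n\big)(b_{n+1})
   =-\tfrac12\,Q_{n+1}'(b_{n+1}). \]
For $n=0$ this is positive by (\ref{first}). For $n\geq1$ it is positive by
property (i), because $m_n(b_{n+1})=1$ and (\ref{alt}) imply
$m_n'(b_{n+1})\geq0$.

Finally, property (i) gives $Q_n(0)\geq2^nwb_n\geq2^nwR_n$, so (c) holds in
the chart $\gamma_n$. Returning to the chart $0$ multiplies $\dot R_n/R_n$
by $1+\gamma_nR_n\geq1$. \qed

\subsection{The onset of chaos}

We claim that there are parameters $c=a_0<a_1<\cdots<1$ such that
\begin{equation}
 E_n=(a_n,a_{n+1}], \label{En}
\end{equation}
and that $a_{n+1}$ is the only solution of $R_n=\zeta_n$ in $D_n$. Assume
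this for the levels below $n$. By Corollary \ref{cor signs}(a) at level
$n-1$ (or by definition if $n=0$), $D_n$ contains the parameters just above
$a_n$. By Lemma \ref{lem boundary} these lie in $E_n$, and
$E_n\cup\{a_n\}$ is compact. Corollary \ref{cor signs}(a) at level $n$
shows that each point of $E_n$ has a left neighbourhood in $E_n$. The left
end point of a component of $E_n$ therefore lies outside $E_n$, so it is
$a_n$. This gives (\ref{En}), with $a_{n+1}<1$ since $R_0=1$ for $a=1$. At
$a_{n+1}$ we must have $R_n=\zeta_n$. Any solution of this equation is a
right end point of $E_n$, again by the corollary, and the claim is proved.

Let $a_\infty=\lim a_n$. Lemma \ref{lem boundary} shows that
$a_\infty\in D_\infty$, and by (\ref{En}) it is the smallest point of this
set. To exclude other points we use the convergence of renormalization.

The function $\psi(x)={\rm sign}(x-c)\sqrt{1-f(x)}$ is a $C^2$
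diffeomorphism from $[0,1]$ onto $[-1,1]$. It conjugates $f_a$ to the even
map
\begin{equation}
 F_a(\xi)=\psi\big(a(1-\xi^2)\big),\qquad\mbox{and}\qquad
 T(\xi^2)=F_a(\xi)^2. \label{even}
\end{equation}
Sullivan's theorem (\cite{Su}, \cite[Ch.\ VI]{MS}, see also \cite{MP})
applies to maps which are a $C^2$ diffeomorphism composed with $\xi^2$ and
are infinitely renormalizable of period doubling type. It states that their
renormalizations converge uniformly to the real-analytic Feigenbaum fixed
point. Through (\ref{even}) this means that for $a\in D_\infty$,
\begin{equation}
 b_n^{-1}T_n(b_nz)\to T_*(z)\ \mbox{ uniformly on $[0,1]$},\qquad
 b_{n+1}/b_n\to\tau\in(0,1). \label{sullivan}
\end{equation}
Here $\tau$ and $T_*$ are universal, and $T_*$ is real-analytic with a
single critical point $\zeta_*$, satisfying $\zeta_*<T_*(0)<1$. Since
$b_n\to0$, this holds in any fixed chart.

\begin{proposition}\label{prop unique}
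$D_\infty=\{a_\infty\}$.
\end{proposition}
Proof: Let $a_*\in D_\infty$. We work in the chart $-1$, where all $T_n$
are convex, and first show that at $a_*$ some $Q_n$ is decreasing in this
chart as well.

The chart $\gamma_n$ is reached through $z\mapsto z/(1+Gz)$ with
$G=1/P_{\gamma_n}$. Property (ii) gives $2b_n/(1+Gb_n)\leq1/G$, that is
$Gb_n\leq1$. So property (i) and (\ref{change}) yield
\begin{equation}
 Q_n(z)\geq2^nw\,(b_n-z)\,\frac{1+Gz}{1+Gb_n}\geq2^{n-1}w\,(b_n-z),
 \qquad 0\leq z\leq b_n. \label{lower}
\end{equation}
Let $\nu_n=T_n''/(T_n')^2\geq0$. On the increasing lap $\nu_n=-(m_n^2)'$ is
decreasing. On $[0,\zeta_{n+1})$ the chain rule therefore gives
\[ 2m_{n+1}m_{n+1}'=\nu_{n+1}
   =\nu_n\circ T_n+\frac{\nu_n}{T_n'\circ T_n}\geq\nu_n(R_n). \]
When convex functions converge to a smooth limit, their derivatives
converge locally uniformly in the interior. Applying this to the rescaled
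$T_n$ and then to the rescaled $m_n$, we see that the convergence in
(\ref{sullivan}) is $C^2$ on compact subsets of $(\zeta_*,1)$. On that
interval $|T_*'|^{-1/2}$ is convex, non-increasing, analytic and
non-constant, so its derivative is negative. Hence $b_n\nu_n(R_n)$ has a
positive limit, and so has $(b_{n+1}-R_{n+1})/b_n$.

Inserting these bounds and (\ref{lower}) into (\ref{rec der}), we find
$\epsilon>0$ such that the numbers $\mu_n=2^{-n}\max_{[0,b_n]}Q_n'$ satisfy
$\mu_{n+1}\leq\mu_n-\epsilon$ for all large $n$. Thus $\mu_k<0$ for some
$k\geq1$.

Suppose that $a_*>a_\infty$. Choose $V=[a',a_*]\subset D_k$ with
$a_\infty<a'<a_*$, so short that $\mu_k<0$ on $V$. Assume inductively that
$V\subset D_n$ for some $n\geq k$. By (\ref{rec der}), (\ref{end}) and
convexity, $Q_n$ is positive and decreasing on $[0,b_n]$ for all $a\in V$.
Convexity also gives $|T_n'(0)|\geq R_n/\zeta_n$ and
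$T_n'(b_n)\geq b_n/(b_n-\zeta_n)$. Therefore
\[ \frac{\dot R_n}{R_n}\geq\frac{Q_n(0)}{\zeta_n}
   \geq\frac{Q_n(b_n)}{\zeta_n}
   \geq\frac{Q_n(b_n)}{b_n\,(1-1/T_n'(b_n))}=\frac{\dot b_n}{b_n}\, . \]
So $R_n/b_n$ is non-decreasing on $V$, and it is smaller than $1$ at $a_*$.
Moreover $R_n>\zeta_n$ on $V$, by (\ref{En}). Hence $V\subset D_{n+1}$.

We conclude that $V\subset D_\infty$. Integrating Corollary
\ref{cor signs}(c) over $V$ shows that $\log R_n(a_*)-\log R_n(a')$ grows at
least like $2^n$. But it is $O(n)$ by (\ref{sullivan}), a contradiction.
\qed\\

For $a\leq a_\infty$ the kneading sequence of $f_a$ is one of those of the
period doubling cascade, or their limit, and these have zero entropy
\cite{MT}. A parameter $a>a_\infty$ lies neither in $D_\infty$ nor in any
$E_n$. So for some $n$ we have $a\in D_n$ and $R_n\geq b_n$. Both laps of
$T_n$ then cover $[0,b_n]$, and $\htop(f_a)\geq2^{-n}\log2$.

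Finally, on $E_n$ the point $b_{n+1}$ has period $2^n$ and multiplier
$-\lambda_n$. We have $\lambda_n<1$ near $a_n$ and $\lambda_n>1$ at
$a_{n+1}$. By Corollary \ref{cor signs}(b) the value $1$ is taken just
once. Altogether we have proved:

\begin{theorem}\label{thm onset}
Let $f\in\calS$ have its critical point at $c\geq1/2$. There is
$a_\infty\in(c,1)$ such that $\htop(af)=0$ iff $a\leq a_\infty$. It is the
only parameter which is infinitely renormalizable of period doubling type.
For each $n\geq0$ there is exactly one parameter $a_n$ at which $c$ has
period $2^n$, of period doubling type, and $a_n$ increases to $a_\infty$.
The multiplier of this cycle passes through $-1$ exactly once between $a_n$
and $a_{n+1}$, with non-zero speed.
\end{theorem}

\subsection{Transversality and Feigenbaum's constant}

For an even unimodal map $F$ write $\rho_n=F^{2^n}(0)$, and normalize the
renormalizations as $\calR^nF(\xi)=F^{2^n}(\rho_n\xi)/\rho_n$. We need the
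following form of the universality theorem \cite{La,EW,Su,Ly} (see
\cite{FMP} for the Banach space setting and \cite{CEL} for the passage from
hyperbolicity to scaling). Let $F_a(\xi)$ be real-analytic in $(a,\xi)$,
even and unimodal with a non-degenerate critical point, and let $F_{a_*}$
be infinitely renormalizable of period doubling type.
\begin{enumerate}
\item[(U1)] The Feigenbaum map is a hyperbolic fixed point of an iterate
$\calR^p$, acting analytically on a neighbourhood in a Banach space of
analytic maps. Its stable manifold has codimension one. For large $n$ and
$a$ near $a_*$, the maps $\calR^nF_a$ form an analytic curve in this space,
which meets the local stable manifold at $a=a_*$.
\item[(U2)] If the intersection is transversal, then for large $n$ there
are parameters $a_n$ with a critical cycle of period $2^n$, of period
doubling type, such that $\delta^n(a_*-a_n)$ has a finite non-zero limit.
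\end{enumerate}

\begin{theorem}\label{thm law}
Let $f\in\calS$ be real-analytic, with $c\geq1/2$. Then the family $af$
crosses the stable manifold of the Feigenbaum fixed point exactly once, and
transversally. There is $C>0$ such that
\[ a_\infty-a_n=(C+o(1))\,\delta^{-n}, \]
and in particular (\ref{law}) holds.
\end{theorem}
Proof: The function $\psi$ is now real-analytic, so (U1) and (U2) apply to
the family (\ref{even}). By Theorem \ref{thm onset} the only crossing is at
$a_*=a_\infty$. Suppose that the curve in (U1) is tangent to the stable
manifold. Its tangent vector then tends to zero under iteration of
$\calR^p$. The ratio $\rho_{n+p}/\rho_n=(\calR^nF_a)^{2^p}(0)$ is a smooth
non-vanishing function of $\calR^nF_a$ near the fixed point. So at
$a_\infty$, and along an arithmetic progression of step $p$,
\[ \frac{\dot\rho_{n+p}}{\rho_{n+p}}-\frac{\dot\rho_n}{\rho_n}\to0,
   \qquad\mbox{whence}\qquad \frac{\dot\rho_n}{\rho_n}=o(n). \]
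But $\rho_n^2=R_n$ by (\ref{even}), and this contradicts Corollary
\ref{cor signs}(c). The crossing is thus transversal. By the uniqueness in
Theorem \ref{thm onset}, the parameters in (U2) are our $a_n$. \qed

\begin{remarks}
Both theorems apply to $\sin\pi x$, and also to non-concave maps such as
the normalized bumps $e^{-k(x-1/2)^2}-e^{-k/4}$ with $k>2$.

If $f\in\calS$ is concave, the theorems hold for any position of $c$.
Indeed, $T$ is then convex in the chart $0$, and the induction in Lemma
\ref{lem convex}(b) shows that every $T_n$ is. Case 2 never occurs, so
property (i) holds with $\gamma_n=0$ and property (ii) is not needed. The
proof of Proposition \ref{prop unique} reduces to its last two paragraphs,
read in the chart $0$ with $k=1$.
\end{remarks}

\begin{example}\label{ex sharp}
Let $0<c<1/2$. We construct $f\in\calS$ with critical point $c$ for which
the entropy returns to zero. Pick $a'\in(c,\frac12)$ and $k$ with
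$a'(1-a')<k<\frac14$. For $K>0$ define a map $\varphi$ with two M\"obius
branches by
\[ \frac1{\varphi(x)}=1+\frac kK\left(\frac1x-\frac1c\right)
   \quad(x\leq c),\qquad
   \frac1{\varphi(x)}=1+K\,\frac{x/c-1}{1-x}\quad(x\geq c). \]
For $c<a<1$ let $x_j=(a\varphi)^j(c)$. Then $x_1=a>c$, and as $K\to\infty$
we have $x_2\to0$ and
\[ \frac1{x_3}-\frac1c\ \to\
   \left(\frac1c-\frac1a\right)\left(\frac k{a(1-a)}-1\right). \]
The limit is positive for $a=a'$. It is negative for $a=\frac12$, and in
that case also $x_4\to0$. We may therefore fix $K$ so that
\begin{equation}
 x_2,x_3<c<x_1\ \ \mbox{for } a=a',\qquad
 x_2,x_4<c<x_1,x_3\ \ \mbox{for } a=\tfrac12. \label{itin}
\end{equation}
These inequalities survive a small $C^0$ perturbation of $\varphi$.

To round off the corner, extend the two branches slightly beyond $[0,1]$.
The function $m=|\varphi'|^{-1/2}$ is positive and affine on either side of
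$c$. Define $\varphi_\epsilon$ by
\[ \varphi_\epsilon(c)=1,\qquad
   \varphi_\epsilon'(x)=(c-x)\left(\epsilon+m(x)^8(x-c)^4\right)^{-1/4}. \]
This is a $C^3$ map with a non-degenerate maximum at $c$. The function
$|\varphi_\epsilon'|^{-1/2}$ is the $\ell^8$-norm of the pair
$(m,\epsilon^{1/8}|x-c|^{-1/2})$. Its second derivative is thus positive,
so $S\varphi_\epsilon<0$. As $\epsilon\to0$ we have
$\varphi_\epsilon\to\varphi$ uniformly. Precomposing with a M\"obius map
close to the identity and fixing $c$, we move the zeros back to $0$ and
$1$. The result is a map $f\in\calS$ which satisfies (\ref{itin}).

For $a=a'$ the interval $[x_2,c]$ covers $[c,x_1]$, which in turn covers
both intervals. For $a=\frac12$ the intervals $[x_2,c]$ and $[x_3,x_1]$ are
mapped monotonically into each other, and the kneading sequence has period
two. Hence
\[ \htop(a'f)\geq\log\frac{1+\sqrt5}2,\qquad \htop\big(\tfrac12f\big)=0,
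   \qquad\mbox{although } a'<\tfrac12 . \]
\end{example}

\end{document}
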